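\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\rank{\operatorname{rank}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[Blenders and robustly transitive endomorphisms]
{Blenders in rapidly oscillating maps: with an application to the existence of robustly transitive endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a closed manifold of dimension at least two carries a $C^1$-robustly transitive endomorphism if and only if its tangent bundle splits non-trivially. In dimension at least three we also determine the homotopy classes that contain such a map. In particular, the three-sphere carries robustly transitive maps of every degree. The proof places a non-invertible blender inside a rapidly oscillating map and leads every unstable disc to it.
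\end{abstract}

\maketitle

\section{Introduction}

We consider two questions about smooth maps that may have critical points. Which closed manifolds carry a robustly transitive map? Which homotopy classes contain one? We answer the first question completely, and the second in dimension at least three. Both answers come from one construction, which combines a blender with fast oscillations.

We begin with the problem and these two tools. Throughout, $M$ is a closed connected smooth manifold of dimension $n$, and an \emph{endomorphism} is a $C^1$ map from $M$ to itself.

\subsection*{Robustly transitive endomorphisms}
An endomorphism is \emph{robustly transitive} if every $C^1$-close map has a dense forward orbit. Expanding maps \cite{Sh} and transitive Anosov diffeomorphisms are the classical examples. Non-hyperbolic ones include the diffeomorphisms of \cite{BD} and the local diffeomorphisms of \cite{LP}. Examples with critical points were found on tori, see \cite{BR,ILP,Mo}.

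Robust transitivity restricts the topology of $M$. Bonatti, D\'iaz and Pujals \cite{BDP} proved that a robustly transitive diffeomorphism has a dominated splitting. Lizana and Ranter \cite{LR} showed that the only surfaces with robustly transitive endomorphisms are the torus and the Klein bottle. Lizana, Potrie, Pujals and Ranter \cite{LPPR} obtained a dominated splitting, in every dimension, for robustly transitive maps with critical points. They deduced that even-dimensional spheres carry no robustly transitive endomorphism, and asked whether $S^3$ carries one.

As far as we know, all earlier examples are derived from algebraic or fibered models, and none was known on a sphere of dimension greater than one. We show that the splitting of the tangent bundle is the only obstruction.

\begin{theorem}\label{t.manifolds}
Let $n\ge2$. Then $M$ carries a robustly transitive endomorphism if and only if $TM$ has a subbundle $E$ with $0<\rank E<n$.
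\end{theorem}

Thus every odd-dimensional closed manifold of dimension at least three carries such a map. So does $S^2\times S^2$, although its Euler characteristic is not zero.

\subsection*{Blenders and non-invertible maps}
Blenders were introduced in \cite{BD}. Our starting point is the work of D\'iaz, Kiriki and Shinohara \cite{DKS} on the non-invertible family
\[
(x,y,z)\longmapsto(\xi x+y,\ \mu+y^2+\kappa x^2+\eta xy,\ y).
\]
There the strongly expanded variable $y$ displaces the center variable $x$. Different branches of the map then overlap in the center direction, and this gives a blender. They recover this model in a very small box of a given system by rescaling, and then lead an unstable manifold to the box.

We follow the same three steps. In our model the center is contracted, and its displacement is again selected by the expanded variable. The overlap makes the iterates of every vertical disc dense in the box. The use of overlapping contractions to prove robust transitivity is well established, see \cite{NP,Mo}. A criterion related to that of Section~\ref{s.blender} appears in \cite{CHT}.

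\subsection*{Oscillations}
The main difficulty is to produce an invariant unstable cone field on a manifold with no geometric structure. We take a very non-integrable plane field $E$, and build a map that oscillates rapidly in the directions transverse to $E$ and much more slowly along $E$.

The map is a composition $\Psi\circ\Phi_\Lambda$ through an auxiliary foliated manifold $P$. The first factor stretches the directions transverse to $E$ by a large number $\Lambda$ and sends them close to the leaves. Its formula resembles that of the universal connections in \cite{NR}. The second factor does not depend on $\Lambda$, and sends the leaves to submanifolds transverse to $E$. Its existence is an instance of Gromov's $h$-principle for maps transverse to a bracket-generating distribution, see \cite{Gr,EM,PS,Bh}. We prove the foliated relative version that we need.

\subsection*{Definitions and statements of the results}
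An endomorphism $g$ is \emph{mixing} if, for all non-empty open sets $U$ and $V$, the set $g^k(U)$ meets $V$ for every large $k$. By Baire's theorem, a mixing map has a dense forward orbit. We call $f$ \emph{robustly mixing} if every $C^1$-close map is mixing.

\begin{theorem}\label{t.classes}
Let $n\ge3$ and let $f_0\colon M\to M$ be continuous. The following are equivalent:
\begin{enumerate}[(1)]
\item $f_0$ is homotopic to a robustly transitive endomorphism;
\item $f_0$ is homotopic to a robustly mixing endomorphism of class $C^\infty$;
\item there is a subbundle $E\subset TM$ with $0<\rank E<n$ such that $f_0^*(TM/E)$ is isomorphic to $TM/E$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c.euler}
Let $n\ge3$. If $\chi(M)=0$, every homotopy class of self-maps of $M$ contains a robustly mixing map. If $\chi(M)\ne0$, no null-homotopic map is robustly transitive. In particular, $S^3$ carries robustly mixing maps of every degree.
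\end{corollary}

The new implication in Theorem~\ref{t.classes} is (3)$\Rightarrow$(2). The implication (1)$\Rightarrow$(3) is deduced from \cite{BDP,LPPR}. The hypothesis $n\ge3$ is needed: by \cite{LR}, no robustly transitive map of the two-torus is homotopic to the identity. Our maps have critical points, so they do not decide whether $S^3$ carries a robustly transitive diffeomorphism.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{s.blender} gives four conditions that imply robust mixing. In Section~\ref{s.twisted} we construct maps transverse to a twisted plane field. The family $\{f_\Lambda\}$ is defined in Section~\ref{s.family}, and Section~\ref{s.verification} shows that it satisfies the four conditions for large $\Lambda$. In Section~\ref{s.proofs} we recall the obstructions and prove the results above.

\section{Blenders for non-invertible maps}\label{s.blender}

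Write $n=r+m$ with $r,m\ge1$, and denote points of $\R^r\times\R^m$ by $(t,z)$. In coordinates we use the maximum norm. Fix a Riemannian metric on $M$, a smooth subbundle $E\subset TM$ of rank $m$, and a smooth $1$-form $\alpha$ with values in a Euclidean space $\R^J$ whose kernel at every point is $E$.

\subsection{Conditions for robust mixing}
For $\kappa>0$ consider the cone field
\[
\cC_\kappa=\{v\in TM:\ |\alpha(v)|\ge\kappa|v|\}.
\]
Let $D$ be a connected $r$-dimensional manifold without boundary. A $C^1$ immersion of $D$ in a Riemannian manifold \emph{has size $\rho$} if some closed ball of radius $\rho$ in $D$, for the induced metric, is compact. Once $\kappa$ is fixed, a \emph{$u$-disc} is such an immersion $j\colon D\to M$ with $dj(TD)\subset\cC_\kappa$.

Consider a chart $(t,z)$ of $M$ whose range contains $[-4,4]^n$, and let $B$ be the box $[-1,1]^n$ in this chart. We impose the following conditions on an endomorphism $f$.

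\begin{enumerate}[(H1)]
\item We have $E^\perp\subset\cC_{2\kappa}$ and $Df(\cC_\kappa)\subset\cC_{2\kappa}$. Moreover, $|Df(v)|\ge3|v|$ for all $v\in\cC_\kappa$.
\item There is $\rho>0$ such that, for every $u$-disc $j\colon D\to M$ of size $\rho$, some $C^1$ map $e\colon[-2,2]^r\to D$ satisfies $f\circ j\circ e(t)=(t,0)$.
\item For each $\omega\in\{-1,1\}^m$ there are a closed cube $I_\omega\subset(-1,1)^r$ and an affine bijection $L_\omega\colon I_\omega\to[-2,2]^r$, multiplying distances by at least $4$, such that
\[
f(t,z)=\left(L_\omega(t),\ \tfrac34z+\tfrac12\omega\right)\quad\text{on } I_\omega\times[-3,3]^m.
\]
\item Every point of $M$ is the image of a regular point of $f$ in the interior of $B$.
\end{enumerate}

Condition (H3) describes the blender, and (H2) leads unstable discs to it.

\begin{theorem}\label{t.criterion}
An endomorphism satisfying (H1)--(H4) is robustly mixing.
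\end{theorem}

\subsection{Proof of Theorem~\ref{t.criterion}}
A \emph{vertical disc} is the graph of a $C^1$ map $h\colon[-\frac32,\frac32]^r\to[-3,3]^m$ with $\|Dh\|\le1$. For $x=(t,z)\in B$ put $d(x,h)=|z-h(t)|$. Note that $d(x,h)\le4$.

\begin{lemma}\label{l.superposition}
Let $g$ be sufficiently $C^1$-close to $f$. For every vertical disc $W$, every $y\in B$ and every $k\ge0$, the set $g^k(W)$ contains a point within distance $4(7/8)^k$ of $y$.
\end{lemma}

\begin{proof}
We may assume that $g-f$ has $C^1$ norm less than $\varepsilon=1/16$ on each set $I_\omega\times[-3,3]^m$.

\smallskip
\noindent\emph{Images of vertical discs.}
Let $h$ define a vertical disc, and write $g(t,h(t))=(g_1(t),g_2(t))$ for $t\in I_\omega$. The map $g_1$ is $\varepsilon$-close to $L_\omega$ in the $C^1$ norm. Hence it is injective, its image contains $[-\frac32,\frac32]^r$, and its inverse has derivative of norm at most $1/3$. Also $|g_2|\le\frac{11}4+\varepsilon$ and $\|Dg_2\|\le\frac34+\varepsilon$. Therefore $h_\omega=g_2\circ g_1^{-1}$ defines a vertical disc, which is contained in the image of the graph of $h$.

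\smallskip
\noindent\emph{Preimages of points.}
Given $y=(t',z')\in B$, choose $\omega$ with $|z'-\omega/2|\le1/2$. Then $y$ is the image under $f$ of the regular point
\[
\left(L_\omega^{-1}(t'),\ \tfrac43(z'-\omega/2)\right),
\]
which is interior to $I_\omega\times[-1,1]^m$. By compactness and the inverse function theorem, if $g$ is close enough to $f$, every $y\in B$ has a $g$-preimage $x=(t,z)$ in some set $I_\omega\times[-1,1]^m\subset B$.

\smallskip
\noindent\emph{Contraction.}
For such $x$ and $y$, put $x'=(t,h(t))$ and $\Delta=d(x,h)$. Apply the mean value inequality to $g-f$ on the segment from $x$ to $x'$. The first coordinates of $g(x')$ and $y$ differ by at most $\varepsilon\Delta\le1/4$, and the second ones by at most $(\frac34+\varepsilon)\Delta$. So $g(x')$ lies on the graph of $h_\omega$, and
\begin{equation}\label{e.contraction}
d(y,h_\omega)\le\left(\tfrac34+2\varepsilon\right)\Delta=\tfrac78\,d(x,h).
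\end{equation}
Now take $k$ successive preimages of $y$ as above, and apply \eqref{e.contraction} $k$ times, starting from $W$.
\end{proof}

\begin{lemma}\label{l.activation}
Let $g$ be sufficiently $C^1$-close to $f$. Every non-empty open set $U\subset M$ has a forward iterate under $g$ that contains a vertical disc.
\end{lemma}

\begin{proof}
By (H1) we may assume that $Dg$ preserves $\cC_\kappa$ and expands its vectors by at least $2$. So if $j$ is a $u$-disc of size $\rho'$, then $g\circ j$ is a $u$-disc of size $2\rho'$. Since $E^\perp\subset\cC_{2\kappa}$, the set $U$ contains a small $u$-disc. Hence some iterate $g^k(U)$ contains the image of a $u$-disc $j$ of size $\rho$.

Take $e$ from (H2). The derivative of $j\circ e$ takes values in $\cC_\kappa$, and $Df$ expands these vectors. As $f\circ j\circ e(t)=(t,0)$, this derivative is bounded independently of $j$. It follows that $g\circ j\circ e$ tends to $t\mapsto(t,0)$ in the $C^1$ norm as $g\to f$, uniformly in $j$. Thus, for $g$ in a neighborhood of $f$ that does not depend on $U$, its image contains a vertical disc. This disc lies in $g^{k+1}(U)$.
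\end{proof}

We can now prove the theorem. By (H4), compactness and the inverse function theorem, $g(B)=M$ for all $g$ close to $f$. Given non-empty open sets $U$ and $V$, choose $y\in B$ with $g(y)\in V$. By the two lemmas, the distance from $y$ to $g^k(U)$ tends to zero. Hence $g^{k+1}(U)$ meets $V$ for every large $k$. \qed

\section{Maps transverse to a twisted plane field}\label{s.twisted}

From now on $m\ge2$. In this section we show that, for a generic plane field, the derivative of a map in the normal directions can be prescribed up to a small error.

\subsection{Twisted plane fields}

\begin{definition}
A coordinate domain $\Omega$ is a \emph{twisted chart} for $E$ if there is a smooth vector field $U$ on $\Omega$, tangent to $E$, whose local flow $\varphi_s$ has the following property. For all $y\in\Omega$ and all small $s_0>0$, the spaces
\[
(\varphi_s^*E)(y)=D\varphi_s(y)^{-1}E(\varphi_s(y)),\qquad |s|\le s_0,
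\]
span $T_yM$. We say that $E$ is \emph{twisted} if such charts cover $M$.
\end{definition}

\begin{lemma}\label{l.twisted}
Every continuous subbundle of $TM$ of rank $m$, with $2\le m<n$, is uniformly approximated by smooth twisted ones.
\end{lemma}

\begin{proof}
We may assume that the subbundle is smooth. In a suitable chart around any point it is spanned by vector fields
\[
\partial_{z_i}+p_i\cdot\partial_t,\qquad 1\le i\le m,
\]
where the functions $p_i$ take values in $\R^r$. Let $U$ and $V$ be the first two of these fields. For $i\ge1$ we have $(\operatorname{ad}U)^iV=q_i\cdot\partial_t$, where
\[
q_1=Up_2-Vp_1,\qquad q_{i+1}=Uq_i-(q_i\cdot\partial_t)p_1.
\]
By induction, $q_i$ is the sum of $\partial_{z_1}^ip_2$ and a polynomial in the other partial derivatives of $p_1$ and $p_2$ of order at most $i$.

Put $\ell=n+r$. By this triangular form, the map that sends the $\ell$-jet of $(p_1,p_2)$ to the $r\times\ell$ matrix $(q_1,\dots,q_\ell)$ is a submersion. The matrices of rank less than $r$ form a finite union of submanifolds of codimension at least $\ell-r+1=n+1$. By Thom's transversality theorem, after a $C^\infty$-small perturbation the matrix has rank $r$ on any given compact part of the chart. This condition is open, so we can achieve it successively on finitely many such parts whose interiors cover $M$.

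Let $y$ lie in one of these interiors, and let $S$ be the span of the spaces $(\varphi_s^*E)(y)$ for $|s|\le s_0$. The curve $s\mapsto(\varphi_s^*V)(y)$ lies in $S$. Hence so do its derivatives at $0$, which are the vectors $q_i(y)\cdot\partial_t$. Since $S$ also contains $E(y)$, we get $S=T_yM$.
\end{proof}

\subsection{Corrugations}
Assume that $E=\ker\alpha$ is twisted, and let $P$ be a closed Riemannian manifold. We identify each twisted chart with an open subset of $\R^n$.

\begin{lemma}\label{l.corrugation}
Let $G\colon P\to M$ and $\tau\colon P\to\R$ be smooth, and let $\Omega$ be a twisted chart. Let $Y\colon P\to\R^n$ be smooth with compact support in $G^{-1}(\Omega)$. For every $\varepsilon>0$ and every neighborhood $O$ of $\supp Y$, there is a smooth map $G'\colon P\to M$, uniformly $\varepsilon$-close to $G$ and equal to $G$ outside $O$, such that
\[
\bigl\|G'^*\alpha-G^*\alpha-\alpha_G(Y)\,d\tau\bigr\|<\varepsilon.
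\]
\end{lemma}

\begin{proof}
Take a smooth function $\beta\colon P\to[0,1]$, equal to $1$ on $\supp Y$, with compact support in $O\cap G^{-1}(\Omega)$. Fix a small $s_0>0$.

For $y$ near $G(\supp\beta)$ and $\theta\in\R/2\pi\mathbb Z$, let $K(y,\theta)$ be the orthogonal projection of $\R^n$ onto $(\varphi_{s_0\sin\theta}^*E)(y)$. Let $\bar K(y)$ be its mean over $\theta$. The images of these projections span $\R^n$, so $\bar K(y)$ is positive definite. Put
\[
X(p,\theta)=Y(p)-K(G(p),\theta)\,\bar K(G(p))^{-1}Y(p).
\]
This function has mean zero in $\theta$ and vanishes for $p\notin\supp Y$. Hence
\[
W(p,\theta)=\int_0^\theta X(p,\theta')\,d\theta'
\]
is periodic in $\theta$. For large $\nu$ define
\[
G_1(p)=G(p)+\nu^{-1}W(p,\nu\tau(p)),\qquad s(p)=s_0\,\beta(p)\sin(\nu\tau(p)),
\]
and $G'(p)=\varphi_{s(p)}(G_1(p))$. Outside $\supp\beta$ we put $G'=G$.

We have $dG'=U\,ds+D\varphi_s\,dG_1$ and $\alpha(U)=0$, so the large term $ds$ does not contribute to $G'^*\alpha$. Moreover, for fixed $s_0$,
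\[
G_1=G+O(\nu^{-1}),\qquad dG_1=dG+X(p,\nu\tau)\,d\tau+O(\nu^{-1}).
\]
On $\supp Y$ we have $\beta=1$, so $X(p,\nu\tau)-Y(p)$ lies in the kernel of $(\varphi_{s(p)}^*\alpha)_{G(p)}$. Elsewhere this vector is zero. Therefore
\[
G'^*\alpha=(\varphi_{s(p)}^*\alpha)_{G(p)}\bigl(dG+Y\,d\tau\bigr)+O(\nu^{-1}).
\]
The first term differs from $\alpha_G(dG+Y\,d\tau)$ by at most $Cs_0$, where $C$ is independent of $s_0$ and $\nu$. Choose $s_0$ small and then $\nu$ large. This also makes $G'$ close to $G$.
\end{proof}

Let $\cH\subset TP$ be a smooth subbundle of rank $r$. A \emph{formal solution} is a pair $(G,A)$, where $G\colon P\to M$ is smooth and $A\colon\cH\to G^*TM$ is a smooth bundle map such that $\alpha\circ A$ is injective on each fiber. A smooth map $G$ is a \emph{solution} if $G^*\alpha$ is injective on each fiber of $\cH$.

\begin{proposition}\label{p.hprinciple}
Let $(G,A)$ be a formal solution with $A=dG|_{\cH}$ near a closed set $Z$. Then $G$ is homotopic to a solution that agrees with $G$ near $Z$.
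\end{proposition}

\begin{proof}
Using a partition of unity and local coordinates on $P$, write
\[
A-dG|_{\cH}=\sum_{i=1}^N Y_i\,d\tau_i|_{\cH}.
\]
Here each $\tau_i$ is a smooth function, and each $Y_i$ is a vector field along $G$ with compact support in $G^{-1}(\Omega_i)\setminus Z$ for some twisted chart $\Omega_i$. We view $Y_i$ as a map to $\R^n$ by means of this chart.

Apply Lemma~\ref{l.corrugation} to the $N$ terms in turn, with modifications supported away from $Z$. For small $\varepsilon$, every intermediate map is close to $G$. It therefore still sends $\supp Y_i$ into $\Omega_i$, and the value of $\alpha$ on $Y_i$ along it is close to $\alpha_G(Y_i)$. The final map $\Psi$ is close to $G$, hence homotopic to it. Also $\Psi^*\alpha|_{\cH}$ is as close as we wish to $\alpha\circ A$, hence injective.
\end{proof}

\section{The one-parameter family $\{f_\Lambda\}$}\label{s.family}

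This section and the next prove the following proposition.

\begin{proposition}\label{p.existence}
Let $f_0\colon M\to M$ be continuous. Suppose that $E\subset TM$ has rank $m$, with $2\le m<n$, and that $f_0^*(TM/E)\cong TM/E$. Then $f_0$ is homotopic to a $C^\infty$ robustly mixing map.
\end{proposition}

Nearby subbundles have isomorphic quotients. So by Lemma~\ref{l.twisted} we may assume that $E$ is smooth and twisted. We may also assume that $f_0$ is smooth.

\subsection{The auxiliary manifold}
Choose embeddings $\psi_0,\psi_1,\dots,\psi_q$ of a neighborhood of $[-2,2]^n$ in $M$ with the following properties:
\begin{itemize}
\item the images of the planes $\{z=\mathrm{const}\}$ are transverse to $E$;
\item the sets $\psi_i((-2,2)^n)$ with $1\le i\le q$ cover $M$;
\item in the coordinates $(t,z)=\psi_0^{-1}$ we have $E=\ker dt$ at $x_0=\psi_0(0)$.
\end{itemize}
Choose $\alpha\colon TM\to\R^J$ with kernel $E$. After a linear change of coordinates in $\R^J$, we have
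\begin{equation}\label{e.alpha}
\alpha_{x_0}=(dt,0).
\end{equation}

Let $S^{2n+3}$ be the unit sphere of $\mathbb C^{n+2}$. We number the coordinates of $\mathbb C^{n+2}$ from $0$ to $n+1$, and put $e_0=(1,0,\dots,0)$. Define
\[
\Sigma=(S^{2n+3})^J,\qquad P=M\times\Sigma\times(\R^m/\mathbb Z^m),
\]
with the product metric. At a point $(x,\zeta,w)\in P$, for $b\in\R^J$, put
\[
H(b)=\bigl(0,\ (\sqrt{-1}\,b_j\zeta_j)_{1\le j\le J},\ 0\bigr),\qquad \cH=H\bigl(\alpha(T_xM)\bigr).
\]
Note that $|H(b)|=|b|$. The bundle $\cH$ has rank $r$ and is isomorphic to the pullback of $TM/E$. It is tangent to a foliation: the leaf through $(x,\zeta,w)$ is obtained by rotating the vectors $\zeta_j$ by the angles $b\in\alpha(T_xM)$.

Identify $TM/E$ with $E^\perp$. The hypothesis of Proposition~\ref{p.existence} then gives a formal solution $(G_0,A_0)$ with $G_0(x,\zeta,w)=f_0(x)$.

Finally, put $\zeta^0=(e_0,\dots,e_0)$. Choose $w_0,\dots,w_q\in\R^m$ that are distinct modulo $\mathbb Z^m$, and let $p_i=(x_0,\zeta^0,w_i)$.

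\subsection{Gates}
We next choose boxes in $P$ that no large disc close to a leaf can avoid. For $\gamma>0$ let
\[
\cK_\gamma=\{v\in TP:\ \operatorname{dist}(v,\cH)\le\gamma|v|\}.
\]
A \emph{gate} is a product $I\times V$ of closed cubes in a foliated chart $(b,y)\in\R^r\times\R^d$ of $P$, whose plaques are the sets $\{y=\mathrm{const}\}$.

\begin{lemma}\label{l.gates}
There are $\gamma_0,\rho>0$ and finitely many pairwise disjoint gates $I_l\times V_l$, containing none of the points $p_i$, with the following property. If an immersion $j'\colon D\to P$ is tangent to $\cK_{\gamma_0}$ and has size $\rho$, then for some $l$ there is a $C^1$ map $e'\colon I_l\to D$ such that
\[
j'(e'(b))\in\{b\}\times V_l\quad\text{for all } b\in I_l.
\]
\end{lemma}

\begin{proof}
Take finitely many foliated charts whose ranges contain $[-2,2]^{r+d}$ and whose cubes $[-1,1]^{r+d}$ cover $P$. We treat these charts in turn, choosing in each of them finitely many transversals $\{b\}\times V$.

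Let $Z$ be the union of the points $p_i$ and the transversals already chosen. In the next chart, each plaque $[-1,1]^r\times\{y\}$ with $y\in[-1,1]^d$ meets $Z$ in a finite set. So there are a non-empty open set $U_y\subset(-1,1)^r$ and a closed cube $V_y\subset(-2,2)^d$ centered at $y$ such that $U_y\times V_y$ misses $Z$. Select finitely many $y$ such that the interiors of the cubes $V_y$ cover $[-1,1]^d$. For these, choose pairwise distinct points $b_y\in U_y$, and add the transversals $\{b_y\}\times V_y$.

All the resulting transversals are pairwise disjoint and avoid the points $p_i$. Thicken them to gates $I_l\times V_l$ with the same properties and with $I_l\subset(-1,1)^r$. There is $\lambda\in(0,1)$ such that, in each chart, the $\lambda$-neighborhood of any point of $[-1,1]^d$ lies in one of the cubes $V_l$ of that chart. Take $\gamma_0$ so small that vectors of $\cK_{\gamma_0}$ satisfy $|dy|\le\frac\lambda4|db|$ on all the cubes $[-2,2]^{r+d}$.

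Let $p\in D$ be the center of a compact ball of radius $\rho$. In one of the charts we have $j'(p)=(b_0,y_0)\in[-1,1]^{r+d}$. Over $(-2,2)^{r+d}$, the map $b\circ j'$ is a local diffeomorphism. Consider a segment in $[-1,1]^r$ starting at $b_0$, and lift it to $D$ starting at $p$. Along the lift, $y$ changes by at most $\lambda/2$. The length of the lift is bounded by a constant that depends only on the charts, and we take $\rho$ larger than this constant. The lift thus stays in a compact set, and so it is defined on the whole segment.

These lifts form a $C^1$ section $e'$ of $b\circ j'$ over $[-1,1]^r$. Along it $|y-y_0|\le\lambda/2$, so $y$ stays in one cube $V_l$. Restrict $e'$ to $I_l$.
\end{proof}

\subsection{The map $\Psi$}
Near $\zeta^0$, use as coordinates on $\Sigma$ the angles $u_j=\arg\zeta_{j,0}$ and the entries $\zeta_{j,c}$ with $c\ge1$. Put $u=(u_1,\dots,u_r)$. Together with $(t,z)$ and $w-w_i$, these give coordinates on $P$ centered at $p_i$. By \eqref{e.alpha}, $du$ is an isomorphism from $\cH$ to $\R^r$ at $p_i$.

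Let $O_i$ be the closed cube of radius $2a$ in these coordinates. We fix $a\in(0,1)$ so small that $du|_{\cH}$ is an isomorphism near each $O_i$, and that the cubes $O_i$ and the gates are pairwise disjoint.

\begin{lemma}\label{l.Psi}
There is a solution $\Psi\colon P\to M$, homotopic to $G_0$, such that
\begin{align}
\Psi&=\psi_i\bigl(R_iu/a,\ (w-w_i)/a\bigr)&&\text{on } O_i,\quad 0\le i\le q,\label{e.PsiO}\\
\Psi&=\psi_0\bigl(T_l(b),\ 0\bigr)&&\text{on each gate } I_l\times V_l.\label{e.Psigate}
\end{align}
Here $R_i$ is the identity or the reflection in the first coordinate of $\R^r$, and $T_l$ is an affine bijection from $I_l$ to $[-2,2]^r$.
\end{lemma}

\begin{proof}
For any choice of $R_i$ and $T_l$, each formula defines a solution near the corresponding box. Indeed, its derivative sends $\cH$ isomorphically onto a plane transverse to $E$.

Formal solutions are the sections of a bundle over $P$. Its fiber at $p$ consists of the pairs $(y,A)$, where $y\in M$ and $A\colon\cH_p\to T_yM$ is linear with $\alpha\circ A$ injective. For fixed $y$, the space of such $A$ is homotopy equivalent to $\mathrm{GL}(r,\R)$. Since $M$ is connected, the fiber has at most two components. If it has two, they are exchanged by a reflection of $\cH_p$.

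We can therefore choose $R_i$, and the orientation of $T_l$, so that at the center of each box the prescribed solution and $(G_0,A_0)$ lie in the same component. A slightly larger box is contractible, so the two sections are homotopic over it. Cutting off these homotopies, we deform $(G_0,A_0)$ to a formal solution that agrees with the prescribed solutions near all the boxes. Now apply Proposition~\ref{p.hprinciple}.
\end{proof}

Since $\Psi$ is a solution and $P$ is compact, there are $c_0>0$ and $0<\gamma\le\min(\gamma_0,1)$ such that
\begin{equation}\label{e.Psicone}
|\alpha(d\Psi(v))|\ge c_0|v|\quad\text{for all } v\in\cK_\gamma.
\end{equation}
Fix $\kappa>0$ and $\eta>0$ with
\begin{equation}\label{e.constants}
2\kappa\|d\Psi\|\le c_0,\qquad E^\perp\subset\cC_{2\kappa},\qquad \eta=\gamma\kappa/4.
\end{equation}

\subsection{The maps $\Phi_\Lambda$}
We make three more choices, all independent of $\Lambda$.

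\smallskip
\noindent$\bullet$ \emph{The rescaled chart.}
By \eqref{e.alpha} there is $0<\delta\le a/5$ such that $\|\alpha-(dt,0)\|<\eta$ on the set $\Omega_0=\psi_0((-5\delta,5\delta)^n)$. On $\Omega_0$ put
\[
(\bar t,\bar z)=(t,z)/\delta.
\]
This is the chart in which we check (H2)--(H4).

\smallskip
\noindent$\bullet$ \emph{The phases.}
Every point of $M$ has a neighborhood carrying a function $\theta$, with values in $\R^J$, such that $\|d\theta-\alpha\|<\eta$. It suffices to take $\theta$ linear in a chart.

Take a fine triangulation of $M$. For $1\le c\le n+1$, let $\Omega_c$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the simplices of dimension $c-1$. These sets cover $M$, and each is a disjoint union of small open sets. So there are smooth functions $\theta_c\colon\Omega_c\to\R^J$ with
\begin{equation}\label{e.phases}
\|d\theta_c-\alpha\|<\eta\quad\text{on }\Omega_c,\qquad 0\le c\le n+1,
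\end{equation}
where we take $\theta_0=(t,0)$.

Choose smooth functions $\beta_c$, with compact support in $\Omega_c$, such that $\sum_c\beta_c^2=1$ and $\beta_0=1$ on $\{|(\bar t,\bar z)|\le4\}$. To obtain them, take a partition of unity whose first function is $1$ on this cube, and divide by its Euclidean norm.

\smallskip
\noindent$\bullet$ \emph{The center displacement.}
Choose pairwise disjoint closed cubes in $(-1,1)^r$, denoted by $Q_\omega$ for $\omega\in\{-1,1\}^m$ and by $Q_i$ for $1\le i\le q$. Let $w\colon M\to\R^m$ be a smooth map such that, in the rescaled chart,
\begin{align}
w&=w_0+a\delta\left(\tfrac34\bar z+\tfrac12\omega\right)&&\text{on } Q_\omega\times[-3,3]^m,\label{e.wblender}\\
w&=w_i+2a\bar z&&\text{on } Q_i\times[-1,1]^m.\label{e.wcover}
\end{align}
The dependence of \eqref{e.wblender} on the cube containing $\bar t$ plays the role of the term $y$ in the first coordinate of the family of \cite{DKS}.

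\smallskip
For $\Lambda>0$ define $\sigma_\Lambda=(\sigma_1,\dots,\sigma_J)\colon M\to\Sigma$ by
\[
\sigma_j(x)=\Bigl(\beta_c(x)\,e^{\sqrt{-1}\,\Lambda\theta_{c,j}(x)}\Bigr)_{0\le c\le n+1},
\]
where $\theta_{c,j}$ is the $j$th component of $\theta_c$. Finally, put
\[
\Phi_\Lambda(x)=(x,\sigma_\Lambda(x),w(x)),\qquad f_\Lambda=\Psi\circ\Phi_\Lambda.
\]

\section{Large frequencies: Proof of Proposition~\ref{p.existence}}\label{s.verification}

The space $\Sigma$ is $n$-connected, and $w$ takes values in $\R^m$. Hence $\Phi_\Lambda$ is homotopic to $x\mapsto(x,\zeta^0,w_0)$. As $\Psi$ is homotopic to $G_0$, the smooth map $f_\Lambda$ is homotopic to $f_0$. The proposition thus follows from Theorem~\ref{t.criterion} and the next two lemmas.

\begin{lemma}\label{l.H1H2}
For all large $\Lambda$, the map $f_\Lambda$ satisfies (H1) and (H2).
\end{lemma}

\begin{proof}
Differentiate $\Phi_\Lambda$ along a vector $v$. The derivatives of $x$, $w$ and the functions $\beta_c$ contribute at most $C|v|$, where $C$ is independent of $\Lambda$. The contribution of the phases differs from $\Lambda H(\alpha(v))$ by a vector of norm
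\[
\Lambda\Bigl(\sum_c\beta_c^2\,|d\theta_c(v)-\alpha(v)|^2\Bigr)^{1/2}\le\eta\Lambda|v|,
\]
by \eqref{e.phases}. So for large $\Lambda$ and $v\in\cC_\kappa$, using \eqref{e.constants}, we get
\[
|d\Phi_\Lambda(v)-\Lambda H(\alpha(v))|\le2\eta\Lambda|v|\le\tfrac\gamma2\Lambda|\alpha(v)|.
\]
The vector $H(\alpha(v))$ lies in $\cH$ and has norm $|\alpha(v)|$. As $\gamma\le1$, it follows that
\begin{equation}\label{e.Phicone}
|d\Phi_\Lambda(v)|\ge\tfrac12\Lambda|\alpha(v)|\ge\tfrac12\Lambda\kappa|v|,\qquad d\Phi_\Lambda(v)\in\cK_\gamma.
\end{equation}

\smallskip
\noindent\textbf{Proof of (H1).}
By \eqref{e.Psicone}, \eqref{e.constants} and \eqref{e.Phicone}, every $v\in\cC_\kappa$ satisfies
\[
|\alpha(Df_\Lambda(v))|\ge c_0|d\Phi_\Lambda(v)|\ge2\kappa|Df_\Lambda(v)|.
\]
The first inequality also gives
\[
|Df_\Lambda(v)|\ge\frac{c_0\kappa\Lambda}{2\|\alpha\|}\,|v|,
\]
which is at least $3|v|$ for large $\Lambda$. The condition on $E^\perp$ is part of \eqref{e.constants}.

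\smallskip
\noindent\textbf{Proof of (H2).}
Take $\rho$ from Lemma~\ref{l.gates}, and let $j$ be a $u$-disc of size $\rho$. By \eqref{e.Phicone}, if $\Lambda\ge2/\kappa$, then $\Phi_\Lambda\circ j$ is an immersion that is tangent to $\cK_{\gamma_0}$ and has size $\rho$. Let $e'\colon I_l\to D$ be given by Lemma~\ref{l.gates}. By \eqref{e.Psigate},
\[
f_\Lambda\circ j\circ e'(b)=\psi_0(T_l(b),0).
\]
Put $e(\bar t)=e'(T_l^{-1}(\delta\bar t))$ for $\bar t\in[-2,2]^r$. Then $f_\Lambda\circ j\circ e(\bar t)=(\bar t,0)$ in the rescaled chart.
\end{proof}

\begin{lemma}\label{l.H3H4}
For all large $\Lambda$, the map $f_\Lambda$ satisfies (H3) and (H4).
\end{lemma}

\begin{proof}
On $\{|(\bar t,\bar z)|\le4\}$ we have $\beta_0=1$, so
\[
\sigma_\Lambda=\bigl(e^{\sqrt{-1}\,\Lambda t_1}e_0,\dots,e^{\sqrt{-1}\,\Lambda t_r}e_0,\ e_0,\dots,e_0\bigr).
\]
For $k\in\mathbb Z^r$ consider the cube
\[
I(k)=\{\bar t:\ |\Lambda\delta\bar t-2\pi k|\le2a\}.
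\]
If $\bar t\in I(k)$, the point $\sigma_\Lambda$ has coordinate $u=\Lambda\delta\bar t-2\pi k$, and its other coordinates vanish. For large $\Lambda$, each $Q_\omega$ contains a cube $I(k_\omega)$, and each $Q_i$ contains a cube $I(k_i)$.

\smallskip
\noindent\textbf{Proof of (H3).}
By \eqref{e.wblender} and $5\delta\le a<1$, the map $\Phi_\Lambda$ sends $I(k_\omega)\times[-3,3]^m$ into $O_0$. On this set, \eqref{e.PsiO} gives
\[
f_\Lambda(\bar t,\bar z)=\psi_0\Bigl(\delta L_\omega(\bar t),\ \delta\bigl(\tfrac34\bar z+\tfrac12\omega\bigr)\Bigr),
\qquad
L_\omega(\bar t)=\frac{R_0(\Lambda\delta\bar t-2\pi k_\omega)}{a\delta}.
\]
The map $L_\omega$ multiplies distances by $\Lambda/a$, which is at least $4$ for large $\Lambda$. The cube $I_\omega=L_\omega^{-1}([-2,2]^r)$ lies in $I(k_\omega)$. In the rescaled chart this is exactly (H3).

\smallskip
\noindent\textbf{Proof of (H4).}
By \eqref{e.wcover}, the map $\Phi_\Lambda$ sends the box $I(k_i)\times[-1,1]^m\subset B$ into $O_i$. There
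\[
f_\Lambda(\bar t,\bar z)=\psi_i\bigl(R_i(\Lambda\delta\bar t-2\pi k_i)/a,\ 2\bar z\bigr).
\]
So $f_\Lambda$ maps the interior of this box diffeomorphically onto $\psi_i((-2,2)^n)$. For $1\le i\le q$, these sets cover $M$.
\end{proof}

\section{Obstructions and proofs of the main results}\label{s.proofs}

\subsection{The necessary condition}
We use the following theorem. It is proved in \cite{BDP} for diffeomorphisms and in \cite{LPPR} for maps with critical points.

\begin{theorem}[\cite{BDP,LPPR}]\label{t.domination}
Let $n\ge2$, and let $f$ be a robustly transitive endomorphism that is a diffeomorphism or has a critical point. Then $f$ has a non-trivial dominated splitting. In particular, along each two-sided orbit there is a splitting $E\oplus F$ of the tangent spaces, with constant positive dimensions, such that $Df(E)\subset E$ and $Df(F)=F$. The weaker space $E$ depends only on the base point and defines a continuous subbundle of $TM$.
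\end{theorem}

We also use a classical fact: $TM$ has a line subbundle if and only if $\chi(M)=0$, and in that case $M$ has a nowhere vanishing vector field. Taking the orthogonal complement of this field, we obtain:
\begin{equation}\label{e.euler}
\text{if $\chi(M)=0$, there is $E\subset TM$ of rank $n-1$ with $TM/E$ trivial.}
\end{equation}

\begin{lemma}\label{l.necessary}
Let $n\ge2$ and let $f$ be robustly transitive. Then there is a subbundle $E\subset TM$ with $0<\rank E<n$ and $f^*(TM/E)\cong TM/E$.
\end{lemma}

\begin{proof}
The map $f$ is surjective, so every point lies on a two-sided orbit. In the cases covered by Theorem~\ref{t.domination}, the derivative $Df$ therefore induces an isomorphism from $TM/E$ to $f^*(TM/E)$.

In the remaining case, $f$ is a covering with $N\ge2$ sheets. Then $\chi(M)=N\chi(M)$, so $\chi(M)=0$, and the subbundle in \eqref{e.euler} has the required property.
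\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t.classes}]
Clearly (2) implies (1). Homotopic maps give isomorphic pullbacks, so (1) implies (3) by Lemma~\ref{l.necessary}.

Assume (3). If $\rank E\ge2$, Proposition~\ref{p.existence} gives (2). If $\rank E=1$, then $\chi(M)=0$. We replace $E$ by the subbundle in \eqref{e.euler}, which has rank $n-1\ge2$ and trivial quotient. Proposition~\ref{p.existence} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.manifolds}]
The condition is necessary by Lemma~\ref{l.necessary}. For $n\ge3$ it is sufficient by Theorem~\ref{t.classes}, applied to the identity map. For $n=2$ it means that $M$ is the torus or the Klein bottle. Both carry expanding maps, and these are robustly transitive \cite{Sh}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.euler}]
If $\chi(M)=0$, then by \eqref{e.euler} every continuous map satisfies condition (3) of Theorem~\ref{t.classes}. If a null-homotopic map is robustly transitive, the bundle $TM/E$ in Lemma~\ref{l.necessary} is trivial and has positive rank. Hence $E^\perp$ has a nowhere vanishing section, and $\chi(M)=0$.
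\end{proof}

\end{document}
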